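\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathtools,amssymb,enumerate,hyperref}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[A limit law for Newman's conjecture]{A limit law for Newman's conjecture in a family of automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Newman's conjecture, proved by Rodgers and Tao for $\zeta$ and by Dobner for the extended Selberg class, says that the Riemann hypothesis fails for every negative-time deformation $\xi_t^F$ of a completed $L$-function. We ask at what time it first fails below a given height $T$.

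We answer this for a harmonically weighted family of cusp forms on $\GL_n$ over $\Q$, of conductor $2^{n+1}q$ with $n,q\to\infty$. The time is of order $T^{-2/3}(\log q)^{-8/3}$ and has an explicit limiting distribution. The smallest gaps between zeros obey the same Poisson law as those of a random unitary matrix. These results are unconditional, for infinitely many $n$, when the number of zeros considered is a small power of $\log q$. They hold for every fixed $T$ if Rankin--Selberg $L$-functions have a fixed zero-free strip.

The main tool is a mean value theorem for ratios of $L$-functions in which the denominators are Dirichlet polynomials of length $q^{\theta}$, with $\theta$ a power of $\log q$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ belong to the extended Selberg class and let $\xi^F$ be its completion. The work of de Bruijn \cite{dB} and Newman \cite{N}, extended to this setting by Dobner \cite{D}, attaches to $F$ deformations $\xi^F_t$ with $\xi_0^F=\xi^F$. There is a constant $\Lambda_F$ such that $\xi^F_t$ satisfies the Riemann hypothesis exactly when $t\ge\Lambda_F$. For $t<0$ the deformation is
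\begin{equation}\label{eq:heat}
\xi_t^F(s)=\frac1{\sqrt{\pi|t|}}\int_{-\infty}^\infty \xi^F(s+iu)e^{-u^2/|t|}\,du .
\end{equation}
Newman conjectured that $\Lambda_\zeta\ge0$, to express the idea that the Riemann hypothesis can only barely be true. This was proved by Rodgers and Tao \cite{RT}, and Dobner \cite{D} proved $\Lambda_F\ge0$ for all $F$.

The zeros found in these proofs escape to infinity as $t\to0^-$. To measure how barely the hypothesis holds at a given height, put
\[
\Lambda_F(T)\coloneqq\sup\{t\le0:\ \xi^F_t\text{ has a zero with }0\le\Re s\le1,\ \Re s\ne\tfrac12,\ |\Im s|\le T\}.
\]
Csordas, Smith and Varga \cite{CSV} observed that two close, well isolated zeros (a \emph{Lehmer pair}) leave the line after a time proportional to the square of their distance. One therefore expects $\Lambda_F(T)$ to be governed by the smallest gap. Among $M$ eigenvalues of a random unitary matrix the smallest gap is about $M^{-1/3}$ times the mean gap, and Ben Arous and Bourgade \cite{BB} give its precise law.

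Far less is known for $L$-functions over $\Q$, even on the generalized Riemann hypothesis. Correlations of zeros have been computed only for test functions of restricted Fourier support; see \cite{RS}, and \cite{BCL} for a one-level density with support $(-4,4)$. Such results cannot detect arbitrarily small gaps. For $\zeta$ the record is one half of the mean gap \cite{BH,DP}, and for the family of Dirichlet $L$-functions it is a somewhat smaller constant \cite{CIS}.

In this paper we determine the law of the smallest gaps, and of $\Lambda_F(T)$, in a family of growing degree. Let $q$ be the least prime exceeding $\exp(n^{11/10})$. In Section 2 we define a probability measure $\Prob$ on cuspidal representations $\pi$ of $\GL_n$ over $\Q$ of conductor $2^{n+1}q$. It is the usual harmonic weight from the Kuznetsov formula. We let $n\to\infty$, and take $T=T(n)$ with $T\log q\ge(\log q)^{\eps}$ for some fixed $\eps>0$. We work in either of two cases.
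\begin{enumerate}[(a)]
\item $T\log q\le(\log q)^{1/100}$ and $n\in\mathcal N$. Here $\mathcal N$ is the set of $n$ for which no cuspidal $L$-function of degree at most $n^{1/200}$ and analytic conductor at most $\exp(n^{1/7})$ has a real zero above $1-3n^{-1/5}$. We prove that $\mathcal N$ is infinite, so this case is unconditional.
\item $T=O(1)$, and there is a $\delta_0\in(0,\frac12]$ such that the finite Rankin--Selberg $L$-function of any two unitary cuspidal representations over $\Q$ has no zero with $\Re s>1-\delta_0$.
\end{enumerate}
The hypothesis in (b) is a quasi-Riemann hypothesis. It is open in general; for Dirichlet $L$-functions see \cite{O}.

\begin{theorem}\label{thm:newman}
In cases (a) and (b), for every $x>0$,
\[
\Prob\Big(\Lambda_{L(\cdot,\pi)}(T)\le-x\,T^{-2/3}(\log q)^{-8/3}\Big)\longrightarrow\exp\Big(-\frac{(2x)^{3/2}}{72\pi^2}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:gaps}
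In cases (a) and (b), with probability tending to one, every nontrivial zero of $L(s,\pi)$ with $|\Im s|\le T$ is simple and lies on the critical line. If $\gamma_1<\gamma_2<\cdots$ are their ordinates, the points
\[
T^{1/3}(\log q)^{4/3}(\gamma_{i+1}-\gamma_i)
\]
converge in law to the Poisson process on $[0,\infty)$ of intensity $y^2\,dy/(24\pi^2)$.
\end{theorem}

This is the law of \cite{BB}. The proof also shows that the closest pair is a Lehmer pair with probability tending to one.

Here is the idea. Dividing a test function $\varphi$ by the $L$-function leaves a remainder $H_\varphi$, which agrees with $\varphi$ at the zeros and varies slowly between them. If $\varphi_1,\dots,\varphi_k$ are narrow peaks, then $\det H_{\varphi_l}(z_i)$ is essentially supported on the event that each peak contains a zero. Its mean square therefore gives the probability of this rare event with a small \emph{relative} error. Determinants of this shape occur for random matrices in \cite{BOS}.

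Peaks of relative width $1/\theta$ require mollifiers of length $q^\theta$, so we need a form of Farmer's ``$\theta=\infty$'' conjecture \cite{F}. The large sieve inequalities of Blomer \cite{Bl} and Jana \cite{J} reach the length of the conductor. To go further we write the mean square as the norm of a Poincar\'e series on a space of lattices. Its terms overlap only where a lattice has $j\ge1$ very short vectors. We estimate the mass there by the spectral theory of $\GL_j$. Each short vector requires a correlation of length $q$ with the $\GL_j$ spectrum. The denominators cannot supply this, because of a zero-free region, and the numerators cannot, because they form a determinant.

The growth of the degree is essential, and we obtain nothing new about $\zeta$ itself.

\subsection{Notation}
We put
\[
\LL=\log q,\quad M=T\LL,\quad \theta=M^{0.41},\quad \kappa=\exp(n^{1/100}),\quad E=\exp(n^{4/5}).
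\]
A quantity is \emph{tame} if it is at most $\exp(n^{O(1)})$, and \emph{negligible} if it is $O(\exp(-n^C))$ for every $C$. Implied constants may depend on fixed parameters, but never on $n$ or on the ranks $r,j$ of Section 4.

A \emph{bump} is a compactly supported function $u$ with $|u^{(m)}|\le C^{m+1}m!^2$. We write $\hat u(a)=\int u(x)e^{xa}dx$. If $u$ vanishes beyond $x_0$, then $\hat u(a)\ll\exp(x_0\Re a-c|a|^{1/2})$ for $\Re a\ge0$. The symbol $\int_{(c)}$ denotes $(2\pi i)^{-1}$ times the integral over the line with real part $c$, and $\Delta$ is the Vandermonde determinant.

\section{The family}

Let $G_r=\GL_r$ act on row vectors, let $U_r$ be the upper unipotent subgroup, and let $P_r$ be the stabilizer of $e_r$. Let $\delta_r$ be the modular character of the Borel subgroup, and $I_r$ the Iwahori subgroup at $2$. Let $\psi(x)$ be the standard character of $\A/\Q$ evaluated at $x/2$, extended to $U_r(\A)$ as usual. Unipotent groups carry the self-dual measures. Fix a nontrivial character $\omega$ modulo $q$ with $\omega(-1)=(-1)^n$, and a nonzero bump $u_0$ supported in $[1,2]$.

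The letter $\nu$ denotes a finitely supported family of partitions $\nu(p)$ indexed by the odd primes, and $|\nu|=\prod p^{|\nu(p)|}$. Suppose $r<n$ and each $\nu(p)$ has at most $r$ parts. Let $W^r_\nu$ be the unit vector in $L^2(U_r(\A)\backslash G_r(\A),\psi)$ proportional to the product of the following local functions.
\begin{enumerate}[(i)]
\item At odd $p$: the spherical function supported on $U_rp^{\nu(p)}G_r(\Z_p)$, with value $\delta_r^{1/2}(p^{\nu(p)})$ at $p^{\nu(p)}$.
\item At $2$: the function supported on $U_rI_r$ which equals $(-1)^{k_{12}+\dots+k_{r-1,r}}$ on $I_r$.
\item At $\infty$: $yk\mapsto\delta_r^{1/2}(y)\prod u_0(y_i)\det k$, for $y$ positive diagonal and $k\in O(r)$.
\end{enumerate}
On $G_n(\A)$ let $W_\nu$ be the unit vector supported on the elements displayed below, with
\[
W_\nu(zu\diag(h,1)k)=\text{const}\cdot\omega(z)\psi(u)|\det h|^{1/2}W_\nu^{n-1}(h)\epsilon(k).
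\]
Here $z$ is central and $k\in O(n)I_nK_0(q)\prod_{p\ne2,q}G_n(\Z_p)$. The group $K_0(q)$ consists of matrices with last row $(0,\dots,0,*)$ modulo $q$. The character $\epsilon$ is $\det k$ at $\infty$, is $(-1)^{k_{12}+\dots+k_{n-1,n}+k_{n1}/2}$ at $2$, and is $\omega_q(k_{nn})$ at $q$. Define the Poincar\'e series
\[
\PP_\nu(g)=\sum_{\gamma\in \Q^\times U_n(\Q)\backslash G_n(\Q)}W_\nu(\gamma g).
\]

The character at $2$ is affine generic. By \cite{KL}, $\PP_\nu$ is cuspidal, and its constituents are supercuspidal of conductor $2^{n+1}$ at $2$. They have conductor exactly $q$ at $q$, since $\omega$ is ramified. We define $\Prob(\pi)$ to be the square norm of the projection of $\PP_\emptyset$ to $\overline\pi$. The proof of Lemma \ref{lem:overlap} shows that $\|\PP_\emptyset\|=1$. By Rankin--Selberg theory, $\Prob(\pi)$ is a local weight at $\infty,2,q$ divided by $L(1,\pi,\mathrm{Ad})$.

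The gamma factor of $L(s,\pi)$ is $\prod\Gamma_\R(s+1+\mu_i)$ with $|\Re\mu_i|<\frac12$, so $L(s,\pi)$ is in the extended Selberg class. Let $s_\nu(\pi)=\prod_p s_{\nu(p)}(\alpha_p)$ be the product of the Schur functions of its local parameters, one of which is $0$ when $p=q$. For a finite sum $A=\sum A_\nu s_\nu$ over partitions with fewer than $n$ parts, put $\PP_A=\sum A_\nu\PP_\nu$. Unfolding and Shintani's formula (see \cite{Mi} for $p=q$) give
\begin{equation}\label{eq:kuz}
\E|A(\pi)|^2=\|\PP_A\|^2 .
\end{equation}

Iwasawa coordinates are analytic in a neighborhood of radius $n^{-O(1)}$ of the identity. It follows that
\begin{equation}\label{eq:smooth}
\text{derivatives of order $m$ along unit vectors are at most }(\text{tame})\cdot(nm)^{O(m)}
\end{equation}
for the functions in (iii). The same holds for their Poincar\'e series when $|\nu|$ is tame, because the number of terms and the measure of the support are then tame. Applying a high power of the Casimir operator to $\PP_\emptyset$, we see that the complement of
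\[
\Omega=\{\pi:\ |\mu_i|\le\kappa\text{ for all }i\}
\]
has negligible probability. The Dirichlet polynomials below take tame values, so we may restrict all averages to $\Omega$.

\section{Proof of the limit laws}

In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Omega,\Prob)$, and
\[
f(z)=L(\tfrac12+z/\LL,\pi),\qquad R_{a,b}=\frac{f(a_1)\cdots f(a_k)}{f(b_1)\cdots f(b_{k'})}.
\]
By a zero we mean a nontrivial zero of $f$. We also regard $R_{a,b}$ as a formal series in the $s_\nu$, and write $\|\cdot\|_0$ for the norm in which these are orthonormal. For positive real parts, Cauchy's identity for Schur functions gives
\begin{equation}\label{eq:cauchy}
\langle R_{a,b},R_{a',b'}\rangle_0=\frac{\prod Z(a_i+\bar a_l')\prod Z(b_i+\bar b_l')}{\prod Z(a_i+\bar b_l')\prod Z(b_i+\bar a_l')},\qquad Z(x)=\sum_{m\text{ odd}}m^{-1-x/\LL}.
\end{equation}
Our main tool is the following theorem, which is proved in Section 4.

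\begin{theorem}\label{thm:mean}
Fix $k,k'\ge0$ and $0<\eta<1$. Let $\Phi(a,b)$ be holomorphic where all real parts are at least $1/\theta$, and suppose that there
\[
\Phi(a,b)\ll\LL^{O(1)}\prod_i e^{(1-\eta)\Re a_i-|a_i/\kappa|^{1/2}}\prod_l e^{\theta\Re b_l-|b_l/\kappa|^{1/2}} .
\]
Define a Dirichlet polynomial by integrating over vertical lines with $\Re a_i>\Re b_l$:
\[
A=\iint\frac{\Delta(a)\Phi(a,b)}{\prod_{i,l}(a_i-b_l)}R_{a,b}\,da\,db .
\]
Then in cases (a) and (b) we have $\E|A(\pi)|^2=\|A\|_0^2+O(e^{-\sqrt n})$.
\end{theorem}

We use four scales, in increasing order:
\[
h_0=M^{-2/5},\qquad h_1=M^{-3/8},\qquad\delta=M^{-1/3},\qquad h_2=M^{-1/4}.
\]

\subsection{Determinants of remainders}
A \emph{peak} of width $h\in[h_0,M^{-1/5}]$ at $\zeta\in i[-2M,2M]$ is a function $\varphi(b)=h^{-1/2}\hat u((b-\zeta)/h)$, where $u$ is a fixed bump supported in $[1,2]$. Put
\[
J_\varphi(z)=\int_{(c)}\frac{\varphi(b)\,db}{(b-z)f(b)}\quad(c\text{ large}),\qquad H_\varphi=\varphi-fJ_\varphi .
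\]
These functions are entire, and $H_\varphi$ interpolates $\varphi$ at the zeros, with multiplicity. Let $K(z)=\int_0^1e^{-xz}dx$ and $(\varphi,\varphi')=\frac1{2\pi}\int_\R\varphi(iy)\overline{\varphi'(iy)}\,dy$.

\begin{lemma}\label{lem:det}
Let $\varphi_1,\dots,\varphi_k$ be peaks at $\zeta_1,\dots,\zeta_k$ and let $D(z)=\det H_{\varphi_l}(z_i)$. Uniformly for bounded $z_i-\zeta_i$ and $z_i'-\zeta_i$,
\[
\langle D(z),D(z')\rangle=\det K(z_i+\bar z_l')\,\det(\varphi_i,\varphi_l)+o(1).
\]
Moreover $\|f(z)^k\|\le\LL^{O(1)}$ for $|\Re z|\le2$ and $|z|\le\LL^{10}$.
\end{lemma}

\begin{proof}
Call $\varphi$ \emph{admissible} if it is a peak times a holomorphic function bounded by $1$ on $\Re b>0$. For admissible functions and $\Re a\ne0$, put
\[
G_\varphi(a)=\varphi(a)1_{\Re a>0}-f(a)J_\varphi(a),\qquad G(a;\varphi)=\det G_{\varphi_l}(a_i).
\]

\subsubsection*{Reflection}
Let $\Re a_1<0$. Let $a'$ be $a$ with $a_1$ replaced by $a_1'=-\bar a_1$, and let $B(b)=(b-a_1')/(b-a_1)$. Each $B\varphi_l$ is admissible, and $G_{B\varphi}(a_1')=-f(a_1')J_\varphi(a_1)$. By partial fractions, $G_{B\varphi}(a_i)-B(a_i)G_\varphi(a_i)$ equals $J_\varphi(a_1)$ times a factor independent of $\varphi$. Row operations now give
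\begin{equation}\label{eq:reflect}
|G(a;\varphi)|=\Big|\frac{f(a_1)}{f(-\bar a_1)}\Big|\prod_{i>1}\Big|\frac{a_i-a_1}{a_i-a_1'}\Big|\cdot|G(a';B\varphi)|.
\end{equation}
Since $n\log\kappa=o(\LL)$, the functional equation bounds the first factor by $2e^{|\Re a_1|}(1+|a_1|/\kappa^3)$ when $\Re a_1$ is bounded. Each factor in the product is at most $1+2|\Re a_1|/|\Re(a_i-a_1')|$.

\subsubsection*{Truncation}
Let $\chi$ be a bump equal to $1$ on $[-1,1-2\eta]$ and supported in $[-2,1-\eta]$, whose right edge is a rescaling of a fixed profile. Put $\chi^*(a)=\int_0^\infty(1-\chi(x))e^{xa}dx$. For $\Re a<0$,
\[
\chi^*(a)\ll|a|^{-1}\exp\big((1-2\eta)\Re a-c|\eta a|^{1/2}\big).
\]
The function $\hat\chi+\chi^*$ continues with a single pole, of residue $-1$ at $0$, and decays to the right. Shifting contours gives, for $\Re z\ge1$ and any $c,c'>0$,
\begin{equation}\label{eq:split}
G_\varphi(z)=\int_{(c)}\hat\chi(a-z)G_\varphi(a)\,da+\int_{(-c')}\chi^*(a-z)G_\varphi(a)\,da+O(\sqrt h).
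\end{equation}
The last term is the deterministic quantity $\int_{(h)}\chi^*(a-z)\varphi(a)\,da$. If $\varphi$ is a peak and $\Re z>-c'$, then $H_\varphi(z)$ equals the sum of the two integrals exactly. We call them the \emph{short} and \emph{long} parts.

Let $G^\eta(z;\varphi)$ be the determinant of the short parts. For $\Re a>c\ge3\LL$ we have $G_\varphi(a)=\int_{(c)}\varphi(b)f(a)/((a-b)f(b))\,db$. By Cauchy's determinant, Theorem \ref{thm:mean} applies to $G^\eta$, with $\Phi$ a constant times $\Delta(b)\prod\hat\chi(a_i-z_i)\varphi_i(b_i)$. Now use \eqref{eq:cauchy} and Cauchy's determinant of size $2k$. The inner product of two such expressions is, up to the error in Theorem \ref{thm:mean}, the integral of their factors $\hat\chi$ and $\varphi$ against
\[
\mathcal A\cdot\det\begin{pmatrix}(a_i+\bar a_l')^{-1}&(a_i-b_l)^{-1}\\ (\bar b_i'-\bar a_l')^{-1}&(\bar b_i'+b_l)^{-1}\end{pmatrix}.
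\]
Here $\mathcal A$ is \eqref{eq:cauchy} with $Z(x)$ replaced by $xZ(x)/\LL$. It is bounded by a polynomial in the variables divided by $\LL$. It is $1+o(1)$ when all four variables with index $i$ are within $O(1)$ of $\zeta_i$, for each $i$.

Take $\Re a_i=\max(\Re z_i,1)$, and take $\Re b_l$ to be the width of $\varphi_l$. A peak of width $h$ has $L^1$ norm $O(\sqrt h)$ there. So terms using an off-diagonal block contribute $o(1)$, and each lower right entry contributes $O(1)$. We obtain two estimates. For admissible functions and bounded $\Re z_i\ge1$,
\begin{equation}\label{eq:apriori}
\|G^{1/8}(z;\varphi)\|\ll w(z)\coloneqq\prod_i(\Re z_i)^{-1/2}(1+|z_i|/\LL)^Ce^{|z_i/\kappa|^{1/2}} .
\end{equation}
In the situation of the lemma, for fixed $\eta$,
\begin{equation}\label{eq:shortgram}
\langle G^\eta(z),G^\eta(z')\rangle=\det\Big(\int_0^1\chi(x)^2e^{-x(z_i+\bar z_l')}dx\Big)\det(\varphi_i,\varphi_l)+o(1).
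\end{equation}

\subsubsection*{An a priori bound}
Let $C_0$ be large in terms of $k$, and fix any $C_1>C_0+10k$. Let $S$ be the supremum of $\|G(z;\varphi)\|/w(z)$ over admissible $\varphi$ and $C_0\le\Re z_i\le C_1$. By the convexity bound $S$ is finite, and the ratio is at most $1$ if some $|z_i|>\kappa^3$.

Otherwise, expand each row by \eqref{eq:split} with $\eta=\frac18$ and $c=\Re z_i$. Choose the numbers $c'\in[C_0,C_0+10k]$ at distance at least $1$ from each other and from all $\Re z_l$. Reflect the long rows by \eqref{eq:reflect}. A short row costs a factor $O(1)$. A long row costs $(\Re z_i)^{O(1)}e^{-\frac34(\Re z_i+c')+c'}\ll e^{-C_0/4}$. Terms containing the last term of \eqref{eq:split} contribute $o(1)$, by induction on $k$. With \eqref{eq:apriori} this gives $S\ll1+e^{-C_0/4}S$. Hence $S\ll1$ for large $n$, with a constant independent of $C_1$.

\subsubsection*{Conclusion}
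Take $\eta$ small, and split row $i$ of $D(z)$ using $c=C_0$ and $c'=i/\eta$. Apply \eqref{eq:reflect} and the bound on $S$. A short row now costs $O(\log(1/\eta))$ and a long row costs $O(\eta^{1/2})$. Thus $\|D-G^\eta\|\ll\eta^{1/2}\log^k(1/\eta)$ for large $n$. Letting $\eta\to0$ in \eqref{eq:shortgram} proves the first claim.

The function $\Delta(z)\prod f(z_i)=\det(z_i^{l-1}f(z_i))$ also satisfies \eqref{eq:reflect}, and its entries satisfy \eqref{eq:split} with no last term. The same argument, using Theorem \ref{thm:mean} with $k'=0$, bounds its norm by $\LL^{O(1)}$ for bounded $\Re z_i$ and $|z_i|\le2\LL^{10}$. Cauchy's integral formula removes the factor $\Delta(z)$.
\end{proof}

Cauchy's formula allows us to differentiate the asymptotic in Lemma \ref{lem:det}. It also allows us to divide $D$ by $z_i-z_l$ whenever $\zeta_i-\zeta_l$ is bounded, since $D$ is alternating. The supremum of any resulting function over bounded $z-\zeta$ has norm $O(1)$.

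\subsection{Locating the zeros}

\begin{lemma}\label{lem:good}
For every $A$ there are a constant $C$ and an event $\Omega_A\subset\Omega$, of probability $1-O(\LL^{-A})$, on which the following holds for $|\Im z|\le\LL^9$:
\[
|f(z)|\le\LL^C\quad(|\Re z|\le1),\qquad |f(z)|\ge\LL^{-C}\quad(h_0\le\Re z\le3\LL).
\]
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{lem:det} and Markov's inequality. Let $m$ be the Dirichlet series of $1/f$, cut off by the edge of a bump between lengths $q^{\theta/2}$ and $q^{\theta/2+1}$. Theorem \ref{thm:mean} with $k=0$ shows that each moment of $m(iy)$ is $\LL^{O(1)}$ for $|y|\le\LL^{10}$.

Both $g=m$ and $g=e^{\theta z/2}(fm-1)$ are holomorphic on $\Re z\ge0$ and bounded there by $e^{\LL^2}(1+|z|)^n$. Apply Cauchy's formula in the variable $a$ with the weight $\exp(-\sqrt{1+(a-i\Im z)/\LL})$. In the required range,
\[
g(z)\ll 1+h_0^{-1}\int_{|y|\le\LL^{10}}|g(iy)|\,dy .
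\]
The right side is $\LL^{O(1)}$ with probability $1-O(\LL^{-A})$. Since $\theta h_0=M^{0.01}$, we then have $|fm-1|\le\frac12$ and $|m|\le\LL^{O(1)}$.
\end{proof}

On $\Omega_A$ every zero in this range has $|\Re\rho|<h_0$. By Jensen's formula, each unit interval contains $O(\log\LL)$ ordinates. Everything estimated below is at least a fixed power of $1/\LL$, so we may work on $\Omega_A$ with $A$ large.

\begin{lemma}\label{lem:cluster}
Fix positive integers $l_1,\dots,l_m$. Let $I_i\subset[-2M,2M]$ be intervals with lengths in $[h_0,h_2]$, separated by a sufficiently large constant times the largest length. The probability that each $I_i$ contains at least $l_i$ ordinates, counted with multiplicity, is $O(\prod|I_i|^{l_i^2})$.
\end{lemma}

\begin{proof}
At $I_i$ place $l_i$ peaks of width $C|I_i|$, with bumps chosen so that the Wronskian matrix of their transforms at $0$ is invertible. Divide $D$ by the Vandermonde determinant of each group of variables, and evaluate it at the zeros. By interpolation the result is the determinant of the divided differences of the $\varphi_l$.

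After rescaling rows and columns, the diagonal blocks are uniformly invertible when $C$ is large, and the other blocks are small because of the separation. So the determinant is $\gg\prod|I_i|^{-l_i^2/2}$. Its supremum has norm $O(1)$, and Chebyshev's inequality finishes the proof.
\end{proof}

Fix a bump $u$ supported in $[1,2]$ with $\|u\|_2=1$, and let $\varphi_x$ be the corresponding peak of width $h_0$ at $ix$. Let $\rho$ be a zero nearest to $ix$. Put $X(x)=|\varphi_x(\rho)|^2/2\pi$ if $|\rho-ix|\le h_1$ and $|\Re\rho|\le h_0$, and put $X(x)=0$ otherwise.

\begin{lemma}\label{lem:corr}
Fix $m$. Let $x_1,\dots,x_m\in[-M,M]$ be at least $h_2/3$ apart, and let $d_i\asymp\delta$. Let $\zeta_1,\dots,\zeta_{2m}$ be the points $ix_l$ and $i(x_l+d_l)$. Then
\[
\E\prod_lX(x_l)X(x_l+d_l)=(2\pi)^{-2m}\det K(\zeta_i-\zeta_l)+o(\delta^{2m}).
\]
\end{lemma}

\begin{proof}
Form $D$ from the peaks at the $\zeta_l$, and apply Lemma \ref{lem:det} after dividing by the difference of the variables in each pair. This gives
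\[
\|D(\zeta)\|^2=\det K(\zeta_i-\zeta_l)+o(\delta^{2m}),\qquad\Big\|\sup_{|z_l-\zeta_l|\le h_1}|D(z)-D(\zeta)|\Big\|=o(\delta^m).
\]
Suppose each $\zeta_l$ has a nearest zero $\rho_l$ within $h_1$. Then $D(\rho)=\det\varphi_l(\rho_i)$, which differs from $\prod\varphi_l(\rho_l)$ by $O(\exp(-M^c))$. It remains to show that the opposite event contributes $o(\delta^{2m})$ to $\|D(\zeta)\|^2$.

Each moment of each entry of $D(\zeta)$ is $\LL^{O(1)}$. This follows from Lemma \ref{lem:det} for $f$, and from Theorem \ref{thm:mean} with $k=0$ for $J_\varphi$. By Cauchy--Schwarz we may therefore restrict to $\Omega_A$.

If there is no zero within $h_1$ of $\zeta_l$, Harnack's inequality and Lemma \ref{lem:good} give $|f|\ge\LL^{-O(1)}$ within $h_1/2$ of $\zeta_l$. In the formula
\[
H_{\varphi_l}(z)=\int_{(3\LL)}\varphi_l(b)\,\frac{f(z)/f(b)-1}{z-b}\,db,
\]
move the part with $|\Im b|\le\LL^9$ to $\Re b=h_0$. Then push it to the left of $\zeta_l$, along the circle of radius $h_1/3$. The decay of $\varphi_l$ on the new contour shows that column $l$ is $O(\exp(-M^c))$, which suffices.
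\end{proof}

\subsection{Deducing Theorem \ref{thm:gaps}}
Consider the ordinates in $[-2M,2M]$. By Lemma \ref{lem:cluster}, outside an event of probability $O(Mh_1^3+Mh_2^8+h_2^3)=o(1)$:
\begin{equation}\label{eq:typical}
\begin{gathered}
\text{no two lie within $3h_1$, no three lie within $h_2$, and}\\
\text{no two at distance at most $1$ from $\pm M$ lie within $h_2$.}
\end{gathered}
\end{equation}
A multiple zero, or a zero off the line together with its reflection, would violate the first condition. This proves the first assertion.

Let $g\ge0$ be continuous with compact support in $(0,\infty)$. Put
\[
Y_m=\int\prod_{l=1}^mX(x_l)X(x_l+d_l)g(d_l/\delta)\,dx_l\,dd_l,
\]
with the $x_l$ restricted as in Lemma \ref{lem:corr}. The determinant in that lemma is always $O(\delta^{2m})$, and is asymptotic to $\prod d_l^2/12$ when the $x_l$ are far apart. Since $M\delta^3=1$,
\[
\E Y_m\to\Big(\int_0^\infty g(y)\frac{y^2\,dy}{24\pi^2}\Big)^m .
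\]

Next we show that all moments of $Y_1$ are bounded. Cut $[-M,M]$ into cells of length $h_2/3$, and fix a large $l$. A cell contributes nothing unless two ordinates near it are within $O(\delta)$ of each other. It contributes $O_l(1)$ if fewer than $l$ ordinates are near it, and it always contributes $O(M)$. By Lemma \ref{lem:cluster} the $p$th moment of its contribution is
\[
\ll h_2\delta^3+M^ph_2^{l^2}\ll h_2/M
\]
when $l$ is large in terms of $p$. These bounds multiply over well separated cells. Splitting the cells into finitely many residue classes proves the claim. As $Y_m\le Y_1^m$, each $Y_m$ is uniformly integrable.

Under \eqref{eq:typical}, $X$ is a sum of disjoint peaks of mass $1+o(1)$ centered at the ordinates. So $Y_m$ is the sum of $\prod(g(d_l/\delta)+o(1))$ over $m$-tuples of distinct gaps $d_l\ll\delta$. The number of such gaps is tight, by Lemma \ref{lem:cluster}. Any limit point of the process of gaps divided by $\delta$ thus has the factorial moments of the stated Poisson process, and equals it. Finally, Lemma \ref{lem:cluster} shows that a gap below $\eps\delta$ has probability $O(\eps^3)$, so the convergence holds on $[0,\infty)$. \qed

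\subsection{Deducing Theorem \ref{thm:newman}}
We work on $\Omega_1$ and assume \eqref{eq:typical}. Regard $\xi$ as a function of $z$. By \eqref{eq:heat}, $\xi_t(z)$ is the mean of $\xi(z+iU)$, where $U$ is a real Gaussian of variance $v=|t|\LL^2/2$. Suppose $v\ll\delta^2$.

Fix a point of the box defining $\Lambda(T)$. Write $\xi=PQ$, where $P$ is the monic polynomial whose roots are the zeros within $h_2/3$ of that point, so that $\deg P\le2$. Put $B=h_2^{-1}\log^2\LL$. The Hadamard product gives
\[
\xi'/\xi(z)=\sum_{|\Im(z-\rho)|\le\LL}(z-\rho)^{-1}+O(1).
\]
With our count of ordinates, this shows that within $h_2/6$ of the point
\[
Q'/Q(z)\ll B,\qquad\sum_{Q(\rho)=0}|z-\rho|^{-2}\ll B^2 .
\]
Using the product again, $Q(z+iU)/Q(z)-1\ll B|U|\exp(O(B^2U^2))$. Since $B\delta\to0$,
\[
\xi_t/Q=P-\tfrac v2P''+o\big(|P|+\delta|P'|+\delta^2|P''|\big).
\]
By Rouch\'e's theorem, the zeros of $\xi_t$ here match those of $P-\frac v2P''$ to within $o(\delta)$. A root on the line which is $\gg\delta$ away from any other root corresponds, by symmetry, to a zero on the line.

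For a pair with gap $d$ and midpoint $z_0$ the polynomial is $(z-z_0)^2+d^2/4-v$. Let $d\asymp\delta$ be the smallest gap and fix $\eps>0$. All zeros in the box are on the line for $v\le(1-\eps)d^2/4$, and two of them are off it for $v=(1+\eps)d^2/4$. Hence $\Lambda_{L(\cdot,\pi)}(T)\sim-d^2/(2\LL^2)$ in probability. Theorem \ref{thm:gaps} gives $\Prob(d\ge y\delta)\to\exp(-y^3/(72\pi^2))$, and Theorem \ref{thm:newman} follows.

We also have $d^2\sum_{Q(\rho)=0}|z_0-\rho|^{-2}\to0$, so this pair is a Lehmer pair in the sense of \cite{CSV}. \qed

\section{Proof of Theorem \ref{thm:mean}}

Moving the contours to the right shows that $A$ is supported on $|\nu|\le N\coloneqq q^{1+k+k'\theta}$.

We first remove partitions with $n$ or more parts. On the family, $s_\nu$ vanishes if $\nu(p)$ has more than $n$ parts. A column of length $n$ contributes a scalar of modulus at most $1$, independent of $\pi$. Let $A^\flat$ and $R^\flat=\prod R_p^\flat$ be the results of applying these rules. The part of $R_p$ of degree $d$ has norm $O(d^{O(1)}p^{-d/2})$, so
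\begin{equation}\label{eq:rows}
\|R_p^\flat-R_p\|_0\ll p^{-n/10}.
\end{equation}
The same bound holds for the terms with more than $n/2$ parts. Both bounds remain true after weighting degree $d$ by $p^{d/10}$. In particular $\|A^\flat\|_0=\|A\|_0+O(e^{-cn})$. By \eqref{eq:kuz} it remains to compare $\|\PP_{A^\flat}\|$ with $\|A^\flat\|_0$.

\subsection{Reduction to short vectors}
To $g\in G_r(\A)$ attach the lattice
\[
\Gamma=\{x\in\Q^r:xg_p\in\Z_p^r\text{ for all }p\},
\]
with norm $|xg_\infty|$ and successive minima $\lambda_d$. For a subspace $V$, we write $\Gamma/V$ for the image of $\Gamma$ in the quotient space.

For $r<n$, split $\nu=(\nu',\nu'')$ after the $r$th part. Let $W^r$ be the $\ell^2$-valued function whose $\nu''$ component is $\sum_{\nu'}A_\nu^\flat W^r_{\nu'}$. Put
\[
\Psi_r(g)=\sum_{\gamma\in U_r(\Q)\backslash P_r(\Q)}W^r(\gamma g),\qquad m_r=|\Psi_r|^2dg\ \text{ on }P_r(\Q)\backslash G_r(\A).
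\]
Expanding along the last column and applying Parseval's identity, as in the usual Whittaker expansion, gives two facts. First, the distribution of $\Gamma/e_r$ under $m_r$ is that of $\Gamma$ under $m_{r-1}$. Second, each $m_r$ has mass $\|A^\flat\|_0^2$. Since $\psi$ is generic, the constant term of $\Psi_r$ along $\Hom(\Q^r/V,V)$ vanishes for every proper subspace $V$ containing $e_r$.

On the support of $m_r$ the lattice has covolume at least $1/N$, and has a flag whose Gram--Schmidt lengths are at most $2$. So its minima are at most $n$, and only $j_0=O(\theta)$ of them can be below $q^{-1/2}$.

We will use the following averaging principle. Suppose a rational unipotent group $1+\Hom(\Q^r/V',V)$, with $V\subset V'$, leaves one of our Poincar\'e series invariant. Suppose its Lie algebra has a basis of elements of norm at most $n^2/\kappa$ which preserve $\Gamma$ and, for $\PP_{A^\flat}$, the level structure at $q$. Then the series differs negligibly at $g$ from its constant term along this group. Indeed, it is periodic under four times each basis element, and we apply \eqref{eq:smooth} in each direction with $m$ a large power of $n$.

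Let $V$ be spanned by lattice vectors of length at most $\tau$, and suppose $\lambda_1(\Gamma/V')\ge\kappa\tau/2$. By transference, tensor products of these vectors with short vectors dual to $\Gamma/V'$ give a basis of the required size preserving $\Gamma$.

The next lemma, like the other lemmas of this section, is proved in Section 5.

\begin{lemma}\label{lem:overlap}
Up to a negligible error,
\[
\big|\|\PP_{A^\flat}\|^2-\|A^\flat\|_0^2\big|\le\sum_{d\ge1}E^{10d}\,m_{n-1}(\lambda_d\le E/q).
\]
\end{lemma}

Put $\tau_j=E\kappa^{2j}/q$, so that $\tau_j\le E^2/q$ for $j\le j_0+1$. Let $C(r,j)$ be the $m_r$-measure of the following event: there is a $j$-dimensional $V\not\ni e_r$, spanned by lattice vectors of length at most $\tau_j$, with $\lambda_1(\Gamma/(V+\Q e_r))\ge\kappa\tau_j$.

Suppose $\lambda_j\le\tau_j$ and $\lambda_{j+1}>\tau_{j+1}$, and let $V$ be spanned by the first $j$ minima. If $e_r\in V$, then $\Psi_r$ is negligible by averaging. Otherwise, either the event just described occurs or $\lambda_{j+1}(\Gamma/e_r)\le\tau_{j+1}$. So, up to a negligible error,
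\begin{equation}\label{eq:descent}
m_r(\lambda_j\le\tau_j)\le C(r,j)+m_r(\lambda_{j+1}\le\tau_{j+1})+m_{r-1}(\lambda_{j+1}\le\tau_{j+1}).
\end{equation}
Let $\beta=n^{-1/5}$ in case (a) and $\beta=\delta_0/5$ in case (b). We will prove
\begin{equation}\label{eq:goal}
C(r,j)\ll q^{-\eta\beta j}\qquad(1\le j\le j_0,\quad n-1-j_0\le r<n).
\end{equation}
The recursion \eqref{eq:descent} stops at $j=j_0$, and $\beta\LL\gg n^{9/10}$. Thus \eqref{eq:goal} and Lemma \ref{lem:overlap} imply Theorem \ref{thm:mean}.

\subsection{Unfolding}
We may take $V=\langle e_1,\dots,e_j\rangle$. For $i>j$, let $\mathsf X_i$ be the group of row operations adding the first $j$ rows to row $i$, and let $\mathsf Y_i$ be its transpose. For $j<i\le r$ put
\[
N_i=U_{r-j}\,\mathsf X_{j+1}\cdots\mathsf X_{i-1}\,\mathsf Y_{i+1}\cdots\mathsf Y_r,\qquad W_{[i]}(g)=\int_{\mathsf X_{j+1}\cdots\mathsf X_{i-1}}W(xg)\,dx,
\]
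where $U_{r-j}$ acts on the last $r-j$ rows. Let $H_i(g)$ be the norm of the exterior product of the first $j$ rows of $g$, taken modulo rows $i+1,\dots,r$. These definitions apply both locally and adelically. We have $H_j\le\dots\le H_r$, and the adelic $H_r$ is the covolume of $\Gamma\cap V$.

The stabilizer of $V$ in $P_r$ is $(G_j\times P_{r-j})\mathsf X_{j+1}\cdots\mathsf X_{r-1}$. By averaging, we may replace $\Psi_r$ in $C(r,j)$ by its constant term along $\mathsf X_{j+1}\cdots\mathsf X_{r-1}$.

The terms of $\Psi_r$ correspond to flags beginning with $e_r$. Suppose the intersection of a flag with $V$ grows at one step but not at the next. Then the group of integration contains a simple root subgroup of that flag, and the term vanishes. Only flags which meet $V$ in their last $j$ steps remain. The constant term is therefore the sum of $W^r_{[r]}(\gamma\gamma'g)$ over rational $\gamma\in U_j\backslash G_j$ and $\gamma'\in U_{r-j}\backslash P_{r-j}$.

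Bound the indicator of our event by $(\tau_j^j/H_r)^{2\beta}$, and apply Parseval's identity on $P_{r-j}$. Up to a negligible error,
\begin{equation}\label{eq:I}
C(r,j)\ll\tau_j^{2\beta j}I,\qquad I=\int_{G_j(\Q)N_r(\A)\backslash G_r(\A)}\Big|\sum_\gamma W^r_{[r]}(\gamma g)\Big|^2H_r(g)^{-2\beta}dg .
\end{equation}
For fixed $g$, the function $h\mapsto W_{[r]}(hg)$ on $G_j$ has compact support modulo $U_j$. Indeed, the support condition on the last $r-j$ rows confines the variable of integration to a compact set. So the inner sum is a Poincar\'e series on $G_j$, and we expand it spectrally.

Let $\sigma_v$ be a generic unitary representation of $G_j(\Q_v)$. Its Whittaker model has the invariant inner product $\int_{U_j\backslash P_j}W_1\overline{W_2}$; see \cite{Be,Ba}. For a function $F$ with the equivariance of $W_{[i]}$, define
\[
\|F\|_{\sigma_v}^2=\int_{G_jN_i\backslash G_r}\sum_{W'}\Big|\int_{U_j\backslash G_j}F(hg)\overline{W'(h)}\,|\det h|^{i-(r+j+1)/2}dh\Big|^2dg,
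\]
where $W'$ runs over an orthonormal basis. The power of $\det h$ accounts for the modular character of $G_jN_i$.

Globally, $\sigma=\sigma_1\boxplus\dots\boxplus\sigma_m$ runs over sums of unitary cuspidal representations of total rank $j$. The measure $d\sigma$ is counting measure times Lebesgue measure on the twists by $|\det|^{it}$. Let $c(\sigma)$ be the least principal congruence level of $\sigma$. Let $\lambda(\sigma)$ be $2$ plus the largest modulus of a coordinate of its infinitesimal character. Put $\qq=c(\sigma)\lambda(\sigma)$ and $S=\{2,\infty\}\cup\{p\mid c(\sigma)\}$.

Langlands' spectral decomposition, together with the factorization of the Petersson norm through Whittaker models (see \cite{BCZ}), gives
\begin{equation}\label{eq:spectral}
I=\int\mathfrak w(\sigma)\,\|H_r^{-\beta}W^r_{[r]}\|_\sigma^2\,d\sigma,
\end{equation}
where
\[
\mathfrak w(\sigma)\le\frac{(2j)^{O(j+|S|)}}{\prod_i\operatorname{Res}_{s=1}L^S(s,\sigma_i\times\bar\sigma_i)\prod_{i<l}|L^S(1,\sigma_i\times\bar\sigma_l)|^2}.
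\]
The norm in \eqref{eq:spectral} is the tensor product of the local norms. At $p\notin S$ these are rescaled so that the spherical $W'$ with $W'(1)=1$ is a unit vector and maximal compact subgroups have volume one. By \cite{LRS} this changes each local norm by a factor $n^{O(j^2)}$.

\begin{lemma}\label{lem:local}
Write $Z_v(W)$ for $H_r^{-\beta}W_{[r]}$, regarded as a vector in the Hilbert space defined by $\|\cdot\|_{\sigma_v}$.
\begin{enumerate}[(i)]
\item For the archimedean function of Section 2,
\[
\|Z_\infty(W)\|\ll n\min(1,\kappa/\lambda(\sigma))^{\beta(r-j)/2}\|W\| .
\]
\item Let $W$ be a linear combination of the local functions at $p$ from Section 2, and let $e(g)$ be the norm of the last row of $g$ modulo the first $j$ rows. Then $Z_p(W)$ is supported on $e(g)\le\min(1,|c(\sigma)/2|_p)$. Its part with $e(g)\le e_0$ has norm at most $e_0^{\beta(r-j)}\||\det|^{-\beta}W\|$.
\item Let $p\notin S$, and let $W=\sum R_\nu W_\nu^r$ correspond to the symmetric function $R=\sum R_\nu s_\nu$. Let $x$ be $p^{\beta-1/2}$ times the parameters of $\bar\sigma_p$. In the rescaled norm, the part of $Z_p(W)$ with $e(g)=1$ is the sequence of coefficients of $s_\nu(y_1,\dots,y_{r-j})$, for $\nu$ with fewer than $r-j$ parts, in
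\[
R(x,y)\prod_{i,l}\Big(1-\frac{y_l}{px_i}\Big).
\]
\end{enumerate}
\end{lemma}

Let $B_j=j^3$ and $Q_0=\exp(n^{1/8})$ in case (a). Let $B_j=j^2\log n$ and $Q_0=\infty$ in case (b). For $j\le j_0$ we have
\begin{equation}\label{eq:numerology}
B_j=o(\beta n),\qquad B_j\log\kappa=o(\beta j\LL).
\end{equation}

\begin{lemma}\label{lem:L}
The set $\mathcal N$ is infinite. In cases (a) and (b) the following hold.
\begin{enumerate}[(i)]
\item $\int_{\qq\le Q}\mathfrak w(\sigma)\,d\sigma\le(nQ)^{O(B_j)}$, and $L^S(1+\beta,\sigma\times\bar\sigma)\le(n\qq)^{O(j^2)}$.
\item For $\Re s\ge1-\beta$, at distance at least $1/\LL$ from its poles, $L^S(s,\sigma)\ll(n\qq(1+|s|))^{O(j^2)}$.
\item The function $1/L^S(s,\sigma)$ is holomorphic and satisfies the same bound for $\Re s\ge1+\beta$. This extends to $\Re s\ge1-\beta$ if $\qq\le Q_0$ and $|\Im s|\le Q_0$.
\end{enumerate}
\end{lemma}

\subsection{Deducing \eqref{eq:goal} from the lemmas}
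Insert the integral defining $A$ into \eqref{eq:spectral}, with the contours far to the right. The integrand is a tensor product over the places, where $\nu''(p)$ is treated as an extra local coordinate.

For $p\notin S$ we have $R_p(x,y)=R_p(x)R_p(y)$. By Lemma \ref{lem:local}(iii), the part of the local vector with $e(g)=1$ is $R_p(x)$ times a vector with constant coefficient $1$. Put
\[
c_{a,b}(m)=m^{-1/2}\Big(\sum_im^{-a_i/\LL}-\sum_lm^{-b_l/\LL}\Big),
\]
and let $\sigma(p^d)$ be the $d$th power sum of the parameters of $\sigma_p$. By Cauchy's identity, that vector has norm at most
\[
\exp\sum_{d\ge1}\frac1d\Big(|c_{a,b}(p^d)|^2+\frac{|\sigma(p^d)|^2}{p^{d(1+2\beta)}}\Big).
\]
The remaining contributions come from $e(g)\le1/p$ and from \eqref{eq:rows}. By Lemma \ref{lem:local}(ii) they have norm $O(n^{O(j^2)}p^{-\beta n/2})$ after division by $R_p(x)$, and the sum of this over $p$ is $o(1)$.

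At the places of $S$ we use Lemma \ref{lem:local}(i) and (ii), with $r-j\ge n/2$. Altogether the vector attached to $R^\flat_{a,b}$ is
\begin{equation}\label{eq:euler}
\frac{\prod_iL^S(1-\beta+a_i/\LL,\bar\sigma)}{\prod_lL^S(1-\beta+b_l/\LL,\bar\sigma)}\,\mathbf v(a,b).
\end{equation}
Here $\mathbf v$ is holomorphic where all real parts are at least $1/\theta$, and there
\[
\|\mathbf v\|\le(n\qq)^{O(j^2)}\min(1,2\kappa/\qq)^{\beta n/4}.
\]

Suppose first that $\qq>Q_0$, which occurs only in case (a). Take all real parts within $1$ of $2\beta\LL+1$. The kernel then costs $N^{2\beta}\kappa^{O(j^2)}=\exp(O(n^{0.91}))$, whereas $\beta n\log Q_0=n^{0.925}$. By Lemma \ref{lem:L}, these $\sigma$ contribute $O(1)$ to $I$.

Now suppose $\qq\le Q_0$. Move the $b$-contours to $\Re b_l=1/\theta$. In case (a) we first discard the ranges $|\Im b_l|\ge\kappa^2$, where the kernel is negligible. Then move the $a$-contours to $\Re a_i=1$, leaving loops at distance $1$ around the poles of \eqref{eq:euler}. In each variable there are at most $j$ poles, counted with multiplicity. They have real part $\beta\LL$, and they are the same for every variable.

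\emph{Any term with more than $j$ variables on loops vanishes.} If the poles are simple, two variables must be evaluated at the same pole, and then $\Delta(a)=0$. The general case follows by continuity in the positions of the poles.

Each variable on a loop costs $q^{(1-\eta)\beta}$. So the norm in \eqref{eq:spectral} is at most
\[
q^{(1-\eta)\beta j}(\kappa\qq)^{O(j^2)}\min(1,2\kappa/\qq)^{\beta n/4}.
\]
Summing dyadically in $\qq$, using Lemma \ref{lem:L}(i) and \eqref{eq:numerology}, we get $I\le q^{2(1-\eta)\beta j}\kappa^{O(B_j)}$. Since $\tau_j\le E^2/q$, inserting this in \eqref{eq:I} proves \eqref{eq:goal}. \qed

\section{Proof of Lemmas}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
Group the terms of the series by the first line of the flag, writing $\PP_{A^\flat}(g)=\sum_v\Psi(g,v)$. Scale $\Gamma$ to have covolume $1$, and let $\Gamma'\supset q\Gamma$ be the sublattice of index $q^{n-1}$ defined by $K_0(q)$.

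A line can contribute only if its primitive vector $v$ satisfies $\Gamma'=\Z v+q\Gamma$ and $\frac12\le|v|\le N^{1/n}$. All minima of $\Gamma$ are then at most $R_0=nN^{1/n}$, and $R_0\le E/2$. Under the measure $\sum_v|\Psi(g,v)|^2dg$, the lattice $|v|^{-1}(\Gamma/v)$ has the distribution given by $m_{n-1}$.

Suppose the vectors of $\Gamma'$ of length at most $R_0$ span a space of dimension $d+1$. Since $\Gamma'/v=q(\Gamma/v)$, for each contributing $v$ the lattice $|v|^{-1}(\Gamma/v)$ has $d$ minima below $E/q$. If $d=0$, then at most one line contributes. This is always so for $\PP_\emptyset$, and hence $\|\PP_\emptyset\|=1$. If $d\ge1$ and $\lambda_1(\Gamma')\ge E^{-3}$, then at most $(3R_0E^3)^{d+1}\le E^{10d}$ lines contribute, and we use Cauchy--Schwarz. If $\lambda_1(\Gamma')<E^{-3}$, then $d\ge1$, and it suffices to show that $\PP_{A^\flat}(g)$ is negligible.

We have $\prod R_0/\lambda_i(\Gamma)\le N^3$ and $\prod qR_0/\lambda_i(\Gamma')\le N^3$, and all factors are at least $1$. Consequently, for either lattice and any $\tau\le1/E$, there is a $\tau'\in[\tau,\tau E/\kappa]$ such that no minimum lies in $(\tau',\kappa\tau']$. Otherwise the product would exceed $\exp(\log^2E/(3\log\kappa))>N^3$.

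Apply this to $\Gamma'$ with $\tau=E^{-3}$, and let $V$ be spanned by its vectors of length at most $\tau'$. This is a proper nonzero subspace. If all these vectors lie in $q\Gamma$, their tensor products with vectors dual to $\Gamma'/V$ preserve both lattices. Averaging and cuspidality then show that $\PP_{A^\flat}(g)$ is negligible.

Otherwise some $v'\in\Gamma'\setminus q\Gamma$ has length at most $E^{-2}$. Apply the gap property to $\Gamma$ with $\tau=E^{-2}$. The resulting proper subspace $V$ contains $v'$. So $\Hom(\Gamma/V,\Gamma\cap V)$ preserves $\Gamma'=\Z v'+q\Gamma$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We first prove that, for any smooth $W$ of compact support modulo $U_r$ and any $\beta\ge0$,
\begin{equation}\label{eq:chain}
b_r\le b_{r-1}\le\dots\le b_{j+1}\le b_j\coloneqq\|H_j^{-\beta}W\|,\qquad b_i\coloneqq\|H_i^{-\beta}W_{[i]}\|_{\sigma_v}.
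\end{equation}
This uses the exchange of roots from \cite{JPSS}. The commutator of $x\in\mathsf X_i$ and $y\in\mathsf Y_{i+1}$ acts by $\psi(x\cdot y)$. Hence $y\mapsto W_{[i+1]}(yg)$ is the Fourier transform of $x\mapsto W_{[i]}(xg)$. The same holds after pairing with $W'$, by our choice of the power of $\det h$. The function $H_i$ is invariant under $N_i\mathsf X_i=N_{i+1}\mathsf Y_{i+1}$. Plancherel's theorem thus gives $\|H_i^{-\beta}W_{[i+1]}\|_{\sigma_v}=b_i$. As $H_{i+1}/H_i\ge1$ is $G_j$-invariant, $b_{i+1}\le b_i$.

For the last inequality, fix $g$ and put $F(h)=(H_j^{-\beta}W)(hg)|\det h|^{-(r-j)/2}$. It is enough to show
\[
\int_{\Q_v^j}\sum_{W'}\Big|\int_{U_j\backslash G_j}F(h)\overline{W'(h)}\psi(e_jhy)|\det h|^{1/2}dh\Big|^2dy\le\int_{U_j\backslash G_j}|F|^2 .
\]
Write $h=ph_w$, where $p\in P_j$ and $h_w$ has last row $w$. Then $dh=|\det h|^{-1}dp\,dw$. Apply Plancherel's theorem in $y$, followed by Bessel's inequality on $U_j\backslash P_j$ for each $w$. This gives the claim and proves \eqref{eq:chain}.

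By the Iwasawa decomposition, every class in $G_jN_i\backslash G_r$ has a representative $g=txk$. Here $t$ is diagonal in the last $r-j$ coordinates, $x\in\mathsf X_i$, and $k$ is in the maximal compact subgroup. The ratio $H_i/H_{i-1}$ equals the norm of $(x,1)$.

(i) By \eqref{eq:chain} we may assume $\lambda=\lambda(\sigma)\ge\kappa$. The spectrum of the Laplacian of $G_j$ on $\sigma_\infty$ is bounded below by $c\lambda^2-O(j^3)\gg\lambda^2$. Where $H_i/H_{i-1}\le\lambda^{1/2}$, a unit left derivative along $G_j$ is a right derivative along a vector of norm $O(\lambda^{1/2})$.

Apply the $m$th power of the Laplacian, with $m$ a large power of $n$, and use \eqref{eq:chain} and \eqref{eq:smooth} for the derivatives of $W$. This region contributes at most $\lambda^{-n}\|W\|$ to $b_i$. Hence $b_i\le\lambda^{-\beta/2}b_{i-1}+\lambda^{-n}\|W\|$. Iterate, and note that $H_j\ge1$ on the support of $W$.

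(ii) Take $i=r$. The function $W$ is right invariant under the principal congruence subgroup of level $2\Z_p$, and is supported where the last row has norm at most $1$. Thus $e(g)=|t_r|\le1/\max(1,|x|)$. The function $h\mapsto W_{[r]}(hg)$ is right invariant under the principal congruence subgroup of level $2t_r\Z_p$. This gives the assertion about the support.

Equivariance under $U_{r-j}$ forces $|t_{j+1}|\le\dots\le|t_r|$, because the conductor of $\psi_p$ is $2\Z_p$. So $H_r(g)\ge|\det g|\,e(g)^{-(r-j)}$. Now apply \eqref{eq:chain}, with exponent $0$, to $|\det|^{-\beta}W$.

(iii) Where $e(g)=1$ we can absorb $x$ into $k$. For $g=\diag(h,h')$ in this region, the integral of $W_{[r]}(xg)$ over $\mathsf X_r$ is $|\det h|^{-1}W_{[r]}(g)$. The function paired with $W'$ is therefore $|\det h|^{1/2-\beta}$ times the unitarily normalized constant term of $W$ along the lower parabolic of type $(j,r-j)$.

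Pair this constant term with the spherical Whittaker function of the Levi subgroup with parameters $(x,y)$. The result unfolds to the pairing of $W$ with a Jacquet integral. By the Casselman--Shalika formula \cite{CS}, that integral is $\prod(1-y_l/(px_i))$ times the normalized spherical Whittaker function of $G_r$. The pairing of the latter with $W$ is $R(x,y)$. Finally, $e(g)=1$ says that the last part of the partition indexing $h'$ is zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:L}]
Let $\sigma,\sigma'$ be cuspidal, of ranks $j,j'$, with levels dividing $c\le Q$ and with $\lambda\le Q$. Let $S$ consist of $\infty$ and the primes dividing $2c$. The conductor of $\sigma\times\bar\sigma'$ is at most $c^{2jj'}$. The functional equation and the Phragm\'en--Lindel\"of principle give
\begin{equation}\label{eq:convex}
L^S(s,\sigma\times\bar\sigma')\ll(Q(2+|s|))^{O(jj')}\qquad(\Re s\ge-2)
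\end{equation}
after removing the possible pole. This proves (ii) and the second half of (i). Cauchy--Schwarz then bounds $|\log L^S(s,\sigma)|$ by $O(j^2\log(nQ))$ for $\Re s\ge1+\beta$.

Part (iii) follows by the Borel--Carath\'eodory theorem, on discs of radius $O(\beta)$, once we know there are no zeros with $\Re s\ge1-2\beta$. In case (b) this is assumed. In case (a) the ranks are at most $n^{1/200}$ and the analytic conductors are at most $\exp(n^{1/7})$. By \cite[Thm.~5.10]{IK} there is then a zero-free region of width $\gg j^{-4}n^{-1/7}\ge n^{-1/6}$, apart from one possible real zero of a self-dual $\sigma$. The definition of $\mathcal N$ keeps that zero below $1-3\beta$.

Suppose that all large $n$ lie outside $\mathcal N$, and let $\sigma_n$ have an offending zero. If $\sigma_n\ne\sigma_{n+1}$, put $\Pi=1\boxplus\sigma_n\boxplus\sigma_{n+1}$. Then $L(s,\Pi\times\bar\Pi)$ has a triple pole at $1$ and four real zeros above $1-3n^{-1/5}$. This contradicts the usual positivity argument; see \cite{HR} and \cite[Lemma~5.9]{IK}. So $\sigma_n$ is eventually constant, and its zeros accumulate at $1$, which is impossible. Hence $\mathcal N$ is infinite.

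For the first half of (i) we follow Brumley \cite{Br}, keeping track of the rank. Let $u\ge0$ be a bump on $(0,\infty)$ with $u(1)=1$, and consider
\[
\Sigma(\sigma,\sigma')=\sum_{(|\nu|,c)=1}s_\nu(\sigma)\overline{s_\nu(\sigma')}\,u(|\nu|/Y).
\]
Choose $Y$ of size $(nQ)^{Cj^2}$ to be the $j$th power of an integer prime to $2c$. Then $\Sigma(\sigma,\sigma)\ge1$, from a term in which each $\nu(p)$ consists of columns of length $j$. By Mellin inversion and \eqref{eq:convex}, $\Sigma$ equals its polar part plus $O(Y^{-3/2})$.

Representations of rank $j$ which are not twists of one another by $|\det|^{it}$ thus give almost orthogonal vectors in a space of dimension $O(Y)$. So there are at most $(nQ)^{O(j^2)}$ of them. Taking $\sigma=\sigma'$ shows that the residue of $L^S(s,\sigma\times\bar\sigma)$ is at least $(nQ)^{-O(j^2)}$.

Now apply the same argument to $\Pi=\sigma\boxplus\sigma'$. Every term in the polar part of $\Sigma(\Pi,\Pi)$ contains the factor $L^S(1,\sigma\times\bar\sigma')$ or its conjugate. This value is therefore at least $(nQ)^{-O((j+j')^2)}$ in modulus. (If $\sigma'=\sigma|\det|^{it}$ with $|t|\le(nQ)^{-Cj^2}$, use the bound for the residue instead.) Multiplying over pairs of constituents gives the exponent $O(j^3)$ required in case (a).

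In case (b), apply the Borel--Carath\'eodory theorem to $L(s,\sigma\times\bar\sigma')$ in the zero-free half-plane, and remove the factors at $S$ using \cite{LRS}. This improves the last lower bound to $(nQ)^{-O(jj'\log n)}$, and gives the exponent $O(j^2\log n)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.
\bibitem{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem{BB} G. Ben Arous and P. Bourgade, \emph{Extreme gaps between eigenvalues of random matrices}, Ann. Probab. 41 (2013), 2648--2681.
\bibitem{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$}, Lecture Notes in Math. 1041, Springer, 1984.
\bibitem{BCZ} R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).
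\bibitem{Bl} V. Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. 232 (2023).
\bibitem{BH} A. Bondarenko and W. Heap, \emph{Half-sized gaps between zeros of the Riemann zeta function}, arXiv:2610.26038.
\bibitem{BOS} A. Borodin, G. Olshanski and E. Strahov, \emph{Giambelli compatible point processes}, Adv. in Appl. Math. 37 (2006).
\bibitem{dB} N. G. de Bruijn, \emph{The roots of trigonometric integrals}, Duke Math. J. 17 (1950), 197--226.
\bibitem{Br} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006).
\bibitem{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).
\bibitem{CIS} J. B. Conrey, H. Iwaniec and K. Soundararajan, \emph{Small gaps between zeros of twisted $L$-functions}, arXiv:1202.2671.
\bibitem{CSV} G. Csordas, W. Smith and R. S. Varga, \emph{Lehmer pairs of zeros, the de Bruijn--Newman constant $\Lambda$, and the Riemann hypothesis}, Constr. Approx. 10 (1994), 107--129.
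\bibitem{D} A. Dobner, \emph{A proof of Newman's conjecture for the extended Selberg class}, Acta Arith. 201 (2021).
\bibitem{DP} B. Durkan and A. Pearce-Crump, \emph{Small and large gaps between zeros of Dirichlet $L$-functions}, arXiv:2610.28527.
\bibitem{F} D. W. Farmer, \emph{Long mollifiers of the Riemann zeta-function}, Mathematika 40 (1993).
\bibitem{HR} J. Hoffstein and D. Ramakrishnan, \emph{Siegel zeros and cusp forms}, Int. Math. Res. Not. (1995).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem{J} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, arXiv:2001.09640.
\bibitem{KL} A. Knightly and C. Li, \emph{Simple supercuspidal representations of $\GL(n)$}, Taiwanese J. Math. 19 (2015).
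\bibitem{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66 (1999). For ramified places see W. M\"uller and B. Speh, Geom. Funct. Anal. 14 (2004).
\bibitem{Mi} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
\bibitem{N} C. M. Newman, \emph{Fourier transforms with only real zeros}, Proc. Amer. Math. Soc. 61 (1976), 245--251.
\bibitem{O} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026.
\bibitem{RT} B. Rodgers and T. Tao, \emph{The de Bruijn--Newman constant is non-negative}, Forum Math. Pi 8 (2020), e6.
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81 (1996).
\end{thebibliography}
\end{document}
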